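# Rademacher type implies Talagrand's influence inequality, and Enflo's inequality down to the exponent p/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen in two directions the theorem of Ivanisvili, van Handel and Volberg that Rademacher type $p$ implies Enflo type $p$. First, each term in Enflo's inequality can be discounted by Talagrand's logarithmic factor, with no loss in the sharp constant. For $p=2$ this proves Talagrand's $L_1$–$L_2$ inequality in every space of type 2, answering a question of Cordero-Erausquin and Eskenazis. Second, Enflo's inequality holds in $L_r$ exactly when $r\ge p/2$.

## 1. Introduction

Let $\Omega=\{-1,1\}^n$ carry the uniform measure $\mu$, and let $X\neq\{0\}$ be a Banach space, regarded as real. Write $x^j$ for $x$ with its $j$-th coordinate flipped. For $f:\Omega\to X$ and $0<r<\infty$, put
$$
D_jf(x)=\frac{f(x)-f(x^j)}2,\qquad |\nabla f|_p=\Big(\sum_j\|D_jf\|^p\Big)^{1/p},\qquad \|f\|_r=(\mathbf E\|f\|^r)^{1/r}.
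$$
For $1\le p\le2$, the Rademacher type constant $T_p=T_p(X)$ is the least $T$ such that $\mathbf E\|\sum\delta_jv_j\|^p\le T^p\sum\|v_j\|^p$ for all finite families $v_j\in X$. Here the $\delta_j$ are independent uniform signs. Let $T_{p,r}(X)$ be the least $T$ such that
$$
\Big\|\frac{f(x)-f(-x)}2\Big\|_r\le T\,\big\||\nabla f|_p\big\|_r\qquad\text{for all }n\text{ and }f. \tag{1}
$$
The Enflo type constant is $T_{p,p}(X)$.

### Previously known results

**The constant.** Ivanisvili, van Handel and Volberg [IVV] proved $T_{p,p}\le\frac{\pi}{\sqrt2}T_p$. Areshidze [A1] improved this to $T_{p,p}\le pT_p$ by proving
$$
\|f-\mathbf Ef\|_p^p\le (pT_p)^p\sum_j\|D_jf\|_p^p. \tag{2}
$$
Fang and Liu [FL, Theorem 1] showed that this is sharp: $\sup_X T_{p,p}(X)/T_p(X)=p$ for $1<p\le2$. We use their result only for optimality statements.

**Logarithmic gains.** Put
$$
\ell_j=\log\frac{\|D_jf\|_p}{\|D_jf\|_1}\qquad(\ell_j=0\text{ if }D_jf=0).
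$$
For $X=\mathbb R$ and $p=2$, Talagrand [T2] proved that, up to a constant factor, the $j$-th term of (2) can be divided by $1+\ell_j$. Cordero-Erausquin and Eskenazis [CE] extended this to spaces of martingale type 2. Under Rademacher type 2 they obtained it with an extra doubly logarithmic factor, and they asked whether that factor is needed.

For type 2, Ivanisvili and Stone [IS] obtained the KKL inequality. They also obtained denominators $h(\ell_j)$ for nondecreasing $h$ with $\int_1^\infty h(t)t^{-2}dt<\infty$. Areshidze [A2] obtained the version with Orlicz norms $L_p(\log L)^{-\gamma}$ for $1<p\le 2$ and every $\gamma<1$. These results stop short of the first power of the logarithm in Talagrand's inequality.

**Other moments.** For $p>1$ and $r\ge1$, type $p$ implies (1) by [IVV, Theorem 1.5] and Kahane's inequality. The proofs in [IVV] and [A1] use convexity of $\|\cdot\|^r$, so they do not apply when $r<1$.

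### New results

**Theorem A.** *Let $1<p\le2$ and let $X$ have type $p$. For every $f:\Omega\to X$,*
$$
\|f-\mathbf Ef\|_p^p\le (pT_p)^p\sum_{j=1}^n\min\Big\{1,\frac{32}{\ell_j}\Big\}\,\|D_jf\|_p^p .
$$
*In particular, every space of Rademacher type 2 satisfies Talagrand's inequality*
$$
\|f-\mathbf Ef\|_2^2\le 132\,T_2^2\sum_{j=1}^n\frac{\|D_jf\|_2^2}{1+\log(\|D_jf\|_2/\|D_jf\|_1)} .
$$

This improves the sharp inequality (2) term by term. The factor $p$ is optimal by [FL]. The order $1/\ell_j$ is optimal already for $X=\mathbb R$: the Ben-Or–Linial tribes function has $\|f-\mathbf Ef\|_p\asymp1$, $\|D_jf\|_p^p\asymp(\log n)/n$ and $\ell_j\asymp_p\log n$. We do not claim the stronger Orlicz form with $\gamma=1$.

**Theorem B.** *Let $1\le p\le2$ and let $X$ have type $p$.*

1. *If $p/2\le r<\infty$ and $\varepsilon>0$, then $T_{p,r}(X)\le(p+\varepsilon)T_p(X)+C(p,r,\varepsilon)$.*
2. *If $0<r<p/2$, then $T_{p,r}(X)=\infty$.*
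3. *For $p>1$ and any $r$, no bound $T_{p,r}\le cT_p+C$ with $c<p$ holds for all Banach spaces.*

The new range is $p/2\le r<1$, endpoint included. Since $T_1=1$ always, the proof at $p=1$ gives an inequality for maps $f$ into an arbitrary metric space:
$$
\mathbf E\sqrt{d(f(x),f(y))}\le C\,\mathbf E\sqrt{\textstyle\sum_j d(f(x),f(x^j))}. \tag{3}
$$
Here $x,y$ are independent and $C$ is universal. For a two-point space this is Talagrand's square-root isoperimetric inequality [T1].

Theorem B rests on a localized form of (2). Write $\mathbf E_A$ for the average over a set $A$, and put $\Gamma(f)=\||\nabla f|_2\|_2$.

**Theorem C.** *Let $1\le p\le 2$, let $X$ have type $p$, and let $A\subset\Omega$ have measure $\alpha>0$. For every $f:\Omega\to X$,*
$$
\mathbf E_A\|f-\mathbf E_Af\|\le pT_p\,\mathbf E_A|\nabla f|_p+26\,\frac{\sqrt{1-\alpha}}{\alpha}\,\Gamma(f).
$$

The set $A$ is arbitrary, and the constant in the remainder does not depend on $X$. For example, choosing a sublevel set of $|\nabla f|_p$ shows that the type constant need only multiply the *median* of the gradient.

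We use averaging over randomly revealed coordinates, as in [A1] (see also [HN]). The new ingredients are:

- coordinate-dependent rates, combined with an auxiliary Poisson equation (§2);
- conditioning the reveal process on an arbitrary set (§3);
- a Lusin-type approximation that lets the best constant bound itself (§§4–5).

**Notation.** Let $\partial_jf=x_jD_jf$, which does not depend on $x_j$. The $D_j$ are commuting projections, and $P_S=\prod_{j\in S}(I-D_j)$ averages over the coordinates in $S$. The Walsh expansion is $f=\sum_U\hat f(U)\chi_U$.

## 2. Proof of Theorem A

We need hypercontractivity for erasures. It is due to Nair and Wang [NW] and was also used in [A2]. We include a proof following Bonami's classical argument.

**Lemma 1.** *Let $1<p\le2$, and let the random set $S$ contain each coordinate independently with probability at least $\varepsilon$. For nonzero $h:\Omega\to X$,*
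$$
(\mathbf E_S\|P_Sh\|_p^p)^{1/p}\le\|h\|_p\,\big(\|h\|_1/\|h\|_p\big)^{\varepsilon/2}.
$$

*Proof.* By Jensen's inequality we may assume that all the probabilities equal $\varepsilon$ and that $h$ is scalar and nonnegative. Put $q=1+(1-\varepsilon)(p-1)$. We claim that the left side is at most $\|h\|_q$.

For $n=1$, normalize $h=1+bx$ with $|b|\le1$. We have
$$
\binom p{2k}=\frac{p(p-1)}{(2k)!}\prod_{i=2}^{2k-1}(i-p).
$$
Since $q\le p\le2$, this gives $(1-\varepsilon)\binom p{2k}\le\frac pq\binom q{2k}$. Hence
$$
\mathbf E_S\|P_Sh\|_p^p=1+(1-\varepsilon)\sum_{k\ge1}\binom p{2k}b^{2k}\le1+\frac pq\big(\|h\|_q^q-1\big)\le\|h\|_q^p .
$$
For general $n$, the map $h\mapsto(P_Sh(x))_{S,x}$ is the tensor power of this positive $L_q\to L_p$ contraction. It is again a contraction by Minkowski's inequality, because $q\le p$. This proves the claim.

Finally, Hölder's inequality gives $\|h\|_q\le\|h\|_1^{\varepsilon/q}\|h\|_p^{1-\varepsilon/q}$, and $q\le2$. ∎

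Fix $f$ and set
$$
J=\{j:\ell_j>32\},\qquad s_j=8/\ell_j\quad(j\in J),\qquad s_j=1\quad(j\notin J).
$$
For $0\le t\le1$, let $S_t$ contain each $j$ independently with probability $ts_j$. Define
$$
N_t=\prod_i(I-ts_iD_i),\qquad N_t^j=\prod_{i\ne j}(I-ts_iD_i)=\mathbf E\,P_{S_t\setminus\{j\}}.
$$

**Step 1: the use of type.** For $t>0$ and arbitrary $h_1,\dots,h_n:\Omega\to X$,
$$
\sum_js_jN_t^jD_jh_j=\frac1t\,\mathbf E_{S_t}\sum_{j\in S_t}x_j\,P_{S_t}\partial_jh_j .
$$
For fixed $S_t$, the vectors $P_{S_t}\partial_jh_j$ do not depend on the signs $(x_i)_{i\in S_t}$. So the type inequality applies conditionally on the other coordinates. Also, $P_{S_t}\partial_jh_j$ is independent of the event $\{j\in S_t\}$. Therefore
$$
\Big\|\sum_js_jN_t^jD_jh_j\Big\|_p\le T_p\,t^{1/p-1}\Big(\sum_js_j\,\mathbf E_{S_t}\|P_{S_t}\partial_jh_j\|_p^p\Big)^{1/p}. \tag{4}
$$

**Step 2: a path from $f$ to $\mathbf Ef$.** Let $\phi(t)=\min\{1,2-2t\}$, and put
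$$
f_t=\phi(t)f+(1-\phi(t))P_Jf,\qquad u=\sum_{U\cap J\ne\emptyset}\frac{\hat f(U)}{|U\cap J|}\chi_U .
$$
Then $f-P_Jf=\sum_{j\in J}D_ju$. We have $N_0f_0=f$. Since $s_j=1$ off $J$, we also have $N_1f_1=N_1P_Jf=\mathbf Ef$.

Differentiate $N_tf_t$, using $-N_t'=\sum_js_jN_t^jD_j$ and $N_tD_j=(1-ts_j)N_t^jD_j$. This gives
$$
f-\mathbf Ef=\int_0^1\sum_js_jN_t^jD_jh_{j,t}\,dt,\qquad
h_{j,t}=f_t+\mathbf 1_{\{j\in J,\ t>1/2\}}\frac{2(1-ts_j)}{s_j}\,u. \tag{5}
$$

**Step 3: estimating the coefficients.** Since $P_J$ is a contraction, $\|\partial_jf_t\|_p\le\|D_jf\|_p$ for all $j$ and $t$.

Now let $j\in J$ and $t>1/2$. Let $S'_\varepsilon\subset J$ be independent of $S_t$ and contain each element of $J$ independently with probability $\varepsilon$. Checking on Walsh functions, with $\int_0^1(1-\varepsilon)^{m-1}d\varepsilon=1/m$, gives
$$
\partial_ju=\int_0^1\mathbf E_{S'_\varepsilon}P_{S'_\varepsilon}\partial_jf\,d\varepsilon .
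$$
The set $S_t\cup S'_\varepsilon$ contains each coordinate independently with probability at least $\min\{\varepsilon,1/2\}\ge\varepsilon/2$. By Minkowski's inequality and Lemma 1,
$$
(\mathbf E_{S_t}\|P_{S_t}\partial_ju\|_p^p)^{1/p}\le\|D_jf\|_p\int_0^1e^{-\varepsilon\ell_j/4}d\varepsilon\le\frac{s_j}2\|D_jf\|_p .
$$
Thus, for $j\in J$ and all $t$,
$$
s_j\,\mathbf E_{S_t}\|P_{S_t}\partial_jh_{j,t}\|_p^p\le 2^ps_j\|D_jf\|_p^p\le\frac{32}{\ell_j}\|D_jf\|_p^p .
$$
For $j\notin J$, the left side is at most $\|D_jf\|_p^p$.

Insert these bounds into (4) and (5), and use $\int_0^1t^{1/p-1}dt=p$. This proves the first inequality of Theorem A. The second follows from $\min\{1,32/\ell\}\le33/(1+\ell)$. ∎

## 3. Localization: proof of Theorem C

In this section $f$ takes values in an arbitrary Banach space. For scalar $\rho$, expanding both factors as affine functions of $x_j$ gives the product rule
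$$
\mathbf E[x_j\rho f]=\mathbf E[\rho\,\partial_jf]+\mathbf E[f\,\partial_j\rho]. \tag{6}
$$

**Lemma 2.** *Let $B$ be a subset of a discrete cube, of measure $a>0$. For $x\in B$, let $B_j(x)=\{y\in B:y_j=x_j\}$. Then*
$$
\mathbf E_{x\in B}\Big\|\sum_j\big(\mathbf E_{B_j(x)}f-\mathbf E_Bf\big)\Big\|\le\mathbf E_\delta\Big\|\sum_j\delta_j\,\mathbf E_B\partial_jf\Big\|+13\frac{\sqrt{1-a}}a\,\Gamma(f).
$$

*Proof.* Write $\Gamma=\Gamma(f)$ and
$$
\rho=\mathbf 1_B/a,\qquad z=a^{-1/2},\qquad t=\|\rho-1\|_2=\sqrt{z^2-1},\qquad\lambda=\sqrt{2\log(1/a)}.
$$
If $Z$ is real and $|D_jZ|\le c_j$, the bounded differences inequality gives $\mathbf Ee^{s(Z-\mathbf EZ)}\le e^{s^2|c|^2/2}$. Here $|c|$ is the Euclidean norm. By Jensen's inequality, $e^{s(\mathbf E_BZ-\mathbf EZ)}\le a^{-1}e^{s^2|c|^2/2}$. Optimizing in $s$ yields
$$
\mathbf E_BZ\le\mathbf EZ+\lambda|c|. \tag{7}
$$
Let $b_j=\mathbf E_Bx_j$. Applying (7) to $Z=\sum b_jx_j$ shows that $|b|\le\lambda$.

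*Passing to uniform signs.* Put $u_j=\mathbf E[x_j\rho\,(f-\mathbf E_Bf)]$ and $H=(\sum\|u_j\|^2)^{1/2}$. For $x\in B$,
$$
\mathbf E_{B_j(x)}f-\mathbf E_Bf=\frac{x_ju_j}{1+x_jb_j}=x_ju_j-\frac{b_ju_j}{1+x_jb_j}.
$$
On $B$, the coordinate $x_j$ equals $\pm1$ with probability $(1\pm b_j)/2$. Hence $\mathbf E_B(1+x_jb_j)^{-1}\le1$, and the last terms contribute at most $|b|H\le\lambda H$ in total. Applying (7) to $Z=\|\sum x_ju_j\|$, we find that the left side of the lemma is at most
$$
\mathbf E_\delta\Big\|\sum\delta_ju_j\Big\|+2\lambda H. \tag{8}
$$

*Replacing $u_j$ by $\mathbf E_B\partial_jf$.* By (6),
$$
u_j=\mathbf E_B\partial_jf+e_j,\qquad e_j=\mathbf E[f\psi_j],\qquad\psi_j=\partial_j\rho-b_j\rho,\qquad \mathbf E\psi_j=0.
$$
Consider the Hilbertian seminorm $\|\psi\|_*^2=\sum_{U\ne\emptyset}\hat\psi(U)^2/|U|$. If $\|x^*\|\le1$, then $\sum_U|U|\,x^*(\hat f(U))^2\le\Gamma^2$. So Cauchy–Schwarz gives $\|\mathbf E[f\psi]\|\le\Gamma\|\psi\|_*$ whenever $\mathbf E\psi=0$. Moreover $\|\rho\|_*\le t$, and
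$$
\sum_j\|\partial_j\rho\|_*^2=\sum_{|U|\ge2}\frac{|U|}{|U|-1}\hat\rho(U)^2\le2t^2 .
$$
Thus $\Psi:=(\sum\|\psi_j\|_*^2)^{1/2}\le t(\sqrt2+\lambda)$, and
$$
\mathbf E_\delta\Big\|\sum\delta_je_j\Big\|\le\Gamma\,\mathbf E_\delta\Big\|\sum\delta_j\psi_j\Big\|_*\le\Gamma\Psi,\qquad\Big(\sum\|e_j\|^2\Big)^{1/2}\le\Gamma\Psi .
$$
Since $\sum\|\mathbf E_B\partial_jf\|^2\le z^2\Gamma^2$, we get $H\le\Gamma(z+\Psi)$. Therefore (8) exceeds $\mathbf E_\delta\|\sum\delta_j\mathbf E_B\partial_jf\|$ by at most
$$
\Gamma\big[t(\sqrt2+\lambda)(1+2\lambda)+2\lambda z\big].
$$
From $\lambda^2=4\log z=2\log(1+t^2)$ we get $\lambda\le z$, $\lambda^2\le2z$ and $\lambda\le\sqrt2\,t$. So the bracket is at most $(5+5\sqrt2)tz\le13\sqrt{1-a}/a$. ∎

Now fix $A$ of measure $\alpha>0$. Let $Q(x,S)$ be the subcube through $x$ with free coordinates $S$. Writing $\mathbf E_{|S|=k}$ for the average over $k$-element sets, define the seminorm
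$$
M_A(f)=\sum_{k=1}^n\frac1k\,\mathbf E_{|S|=k}\,\mathbf E_{x\in A}\,\mathbf E_\delta\Big\|\sum_{j\in S}\delta_j\,\mathbf E_{A\cap Q(x,S)}\partial_jf\Big\| .
$$
Theorem C follows from parts (a) and (b) of the next proposition.

**Proposition 3.**

- **(a)** $\mathbf E_A\|f-\mathbf E_Af\|\le M_A(f)+26\frac{\sqrt{1-\alpha}}\alpha\Gamma(f)$.
- **(b)** *If $f$ takes values in $X$, then $M_A(f)\le pT_p(X)\,\mathbf E_A|\nabla f|_p$.*
- **(c)** *If $f=0$ on $A$, then $M_A(f)\le\frac2\alpha\mathbf E|\nabla f|_2$.*

*Proof.* We use two facts. First, for $c_j\ge0$ and $q\ge1$, Jensen's inequality gives
$$
\sum_{k=1}^n\frac1k\mathbf E_{|S|=k}\Big(\sum_{j\in S}c_j^q\Big)^{1/q}\le\sum_{k=1}^n\frac{(k/n)^{1/q}}k\Big(\sum_jc_j^q\Big)^{1/q}\le q\Big(\sum_jc_j^q\Big)^{1/q}. \tag{9}
$$
Second, for fixed $S$ the subcubes $Q=Q(x,S)$ partition $\Omega$. If $a_Q$ is the density of $A$ in $Q$, then a uniform point of $A$ lies in $Q$ with probability $\mu(Q)a_Q/\alpha$.

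(a) For $x\in A$, let $m_S(x)=\mathbf E_{A\cap Q(x,S)}f$. Then $m_\emptyset=f$ and $m_{[n]}=\mathbf E_Af$. Deleting a random element from a random $k$-set gives a random $(k-1)$-set. Hence, by telescoping,
$$
f(x)-\mathbf E_Af=\sum_{k=1}^n\frac1k\mathbf E_{|S|=k}\sum_{j\in S}\big(m_{S\setminus\{j\}}(x)-m_S(x)\big).
$$
Take norms, and apply Lemma 2 with $B=A\cap Q$ in each subcube that meets $A$. The main terms add up to $M_A(f)$. For fixed $S$, by Cauchy–Schwarz, the remainders add up to at most
$$
\frac{13}\alpha\sum_Q\mu(Q)\sqrt{1-a_Q}\,\Gamma(f|_Q)\le13\frac{\sqrt{1-\alpha}}\alpha\Big(\sum_{j\in S}\|D_jf\|_2^2\Big)^{1/2}.
$$
Now use (9) with $q=2$.

(b) Move the average over $A\cap Q$ outside the norm. Then apply the type inequality at each point of $A$, and use (9) with $q=p$.

(c) On a subcube $Q$ that meets $A$, let $\rho=\mathbf 1_{A\cap Q}/a_Q$. Since $\rho f=0$, (6) gives $\mathbf E_{A\cap Q}\partial_jf=-\mathbf E_Q[f\,\partial_j\rho]$ for $j\in S$.

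We have $\|f\|\,|\partial_j\rho|\le\|\partial_jf\|/a_Q$ pointwise. Indeed, the left side vanishes at $y$ unless $y\notin A$ and $y^j\in A$, and in that case equality holds. Therefore
$$
\mathbf E_\delta\Big\|\sum_{j\in S}\delta_j\mathbf E_{A\cap Q}\partial_jf\Big\|\le\mathbf E_Q\Big[\|f\|\Big(\sum_{j\in S}|\partial_j\rho|^2\Big)^{1/2}\Big]\le\frac1{a_Q}\mathbf E_Q\Big(\sum_{j\in S}\|D_jf\|^2\Big)^{1/2}.
$$
Sum with the weights $\mu(Q)a_Q/\alpha$, and use (9) with $q=2$. ∎

## 4. A Lusin-type approximation

Fix $p$, $X$ and $n$, and put
$$
\theta=p/2,\qquad w_f=|\nabla f|_p^{\theta}=\Big(\sum_j\|D_jf\|^{2\theta}\Big)^{1/2}.
$$
Let $K$ be the least number $\ge1$ such that
$$
\inf_{c\in X}\mathbf E\|f-c\|^\theta\le K\,\mathbf Ew_f\qquad\text{for all }f:\Omega\to X. \tag{10}
$$
For independent $x,y$, resampling one coordinate at a time gives $\mathbf E\|f(x)-f(y)\|^\theta\le\sum_j\mathbf E\|D_jf\|^\theta$. So $K\le n$. Our goal is a bound on $K$ that does not depend on $n$.

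Regard $X$ as a subspace of $Y=\ell_\infty(B_{X^*})$. The next lemma converts $L_1$ control of $w_f$ into $L_2$ control of a gradient. Its cost is expressed through $K$ itself.

**Lemma 4.** *Let $1\le p<2$, $\mathbf Ew_f=1$, $R>0$ and $0<\eta<1$. There is a set $G$ with $\mu(G)\ge1-\eta$ and the following property. If $\emptyset\ne A\subset G$ and $\operatorname{diam}f(A)\le R$, then some $g:\Omega\to Y$ agrees with $f$ on $A$ and satisfies*
$$
\Gamma(g)\le C_{p,\eta}R^{1-\theta}\sqrt K .
$$

*Proof.* Let $L=\sum_jD_j$, and let $s>0$. We have
$$
(I+sL)^{-1}=\int_0^\infty e^{-\tau}\prod_j\big(I-(1-e^{-s\tau})D_j\big)\,d\tau .
$$
Thus $(I+sL)^{-1}\varphi(x)=\mathbf E_\xi\,\varphi(x\xi)$, where $x\xi$ is the coordinatewise product. Here $\xi$ equals 1 outside a random set $S$ and is uniform on $S$, and $\mathbf P(j\in S)=s/(1+s)\le s$.

Inequality (10) also holds on subcubes, by adding dummy variables. Applying it on each $Q(x,S)$, and then using Jensen's inequality in $S$, gives
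$$
\mathbf E\|f(x)-f(x\xi)\|^\theta\le2K\,\mathbf E\Big(\sum_{j\in S}\|D_jf(x)\|^p\Big)^{1/2}\le2K\sqrt s. \tag{11}
$$

*One scale.* Fix $k\ge1$ and choose
$$
h=2^{-k}R,\qquad\eta_k=\frac{\eta}{4k^2},\qquad\lambda=\frac K{\eta_k},\qquad\sqrt s=\frac{h^\theta}{8\lambda}.
$$
The pseudometric $d(x,y)=\min\{\|f(x)-f(y)\|,h\}$ is at most $h^{1-\theta}\|f(x)-f(y)\|^\theta$. Define
$$
o(x)=\mathbf E_\xi\, d(x,x\xi),\qquad V=(I+sL)^{-1}w_f,\qquad G_k=\{o\le h/4,\ V\le\lambda\}.
$$
By (11), $\mathbf Eo\le\eta_kh/4$. Also $V\ge0$ and $\mathbf EV=1$. Markov's inequality gives $\mu(G_k)\ge1-2\eta_k$.

Let $\tilde V=\min\{V,2\lambda\}$ and $b_j(x)=\mathbf E_\xi\, d(x\xi,x^j\xi)$. Give the edge $\{x,x^j\}$ the length
$$
\omega^k_j(x)=b_j(x)\,\mathbf 1_{\{V(x)<2\lambda,\ V(x^j)<2\lambda\}}+\frac h\lambda|D_j\tilde V(x)| .
$$

**Claim.** If $x,y\in G_k$ and $\|f(x)-f(y)\|\ge h$, then every path from $x$ to $y$ has $\omega^k$-length at least $h/2$.

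If the path meets $\{V\ge2\lambda\}$, then $\tilde V$ varies by at least $\lambda$ along it, so the second terms contribute at least $h/2$. Otherwise the first terms contribute at least
$$
\mathbf E_\xi\, d(x\xi,y\xi)\ge d(x,y)-o(x)-o(y)\ge h/2 .
$$
This proves the claim.

We next bound the size of $\omega^k$. Minkowski's inequality gives $(\sum_jb_j^2)^{1/2}\le2h^{1-\theta}V$, and we have $\mathbf E[V^2\mathbf 1_{V<2\lambda}]\le2\lambda$. Since truncation is monotone and 1-Lipschitz,
$$
\sum_j\mathbf E(D_j\tilde V)^2\le\sum_j\mathbf E[D_j\tilde V\,D_jV]=\mathbf E[\tilde V\,LV]=\frac{\mathbf E[\tilde V(w_f-V)]}s\le\frac{2\lambda}s .
$$
Combining these bounds,
$$
\Big(\mathbf E\sum_j(\omega_j^k)^2\Big)^{1/2}\le2h^{1-\theta}\sqrt{2\lambda}+\frac h\lambda\sqrt{\frac{2\lambda}s}=10\,(2^{-k}R)^{1-\theta}\sqrt{2K/\eta_k}. \tag{12}
$$

*All scales.* Let $G=\bigcap_kG_k$ and $\omega=4\sum_k\omega^k$. Then $\mu(G)\ge1-\eta$. Because $\theta<1$, the bounds (12) are summable, and
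$$
\Big(\mathbf E\sum_j\omega_j^2\Big)^{1/2}\le C_{p,\eta}R^{1-\theta}\sqrt K .
$$
Let $d_\omega$ be the shortest-path pseudometric for the lengths $\omega$. For $x,y\in A$ with $f(x)\ne f(y)$, choose $k\ge1$ with $2^{-k}R\le\|f(x)-f(y)\|\le2^{1-k}R$. The claim gives $d_\omega(x,y)\ge\|f(x)-f(y)\|$.

McShane's formula
$$
g(y)(x^*)=\min_{x\in A}\big\{x^*(f(x))+d_\omega(x,y)\big\}
$$
therefore defines a $Y$-valued extension of $f|_A$ that is 1-Lipschitz for $d_\omega$. In particular $\|D_jg\|\le\omega_j/2$, which gives the bound on $\Gamma(g)$. ∎

## 5. Proof of Theorem B

We use Talagrand's scalar Poincaré inequality [T1]: for real $Z$ and $1\le q<\infty$,
$$
\|Z-\mathbf EZ\|_q\le C_q\big\||\nabla Z|_2\big\|_q ,
$$
with $C_q$ independent of $n$. It also follows from [IVV, Theorem 1.5] and Khintchine's inequality. If $Z=\|f-c\|^\theta$, then $|D_jZ|\le\|D_jf\|^\theta$, so
$$
\|Z-\mathbf EZ\|_q\le C_q\|w_f\|_q. \tag{13}
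$$

**Proposition 5.** *For $1\le p\le2$ and $0<\varepsilon<1$, the constant in (10) satisfies $K\le(1+\varepsilon)(pT_p)^\theta+C_{p,\varepsilon}$.*

*Proof.* For $p=2$, this follows from Theorem C with $A=\Omega$. So let $p<2$. Below, $C$ depends only on $p$ and $\varepsilon$.

Take $f$ with $\mathbf Ew_f=1$, translated so that $\mathbf E\|f\|^\theta\le2K$. Let $R=2(16K/\varepsilon)^{1/\theta}$, and let $G$ be given by Lemma 4 with $\eta=\varepsilon/8$. Put
$$
A=\{w_f\le1+\varepsilon\}\cap\{\|f\|\le R/2\}\cap G .
$$
By Markov's inequality, $\alpha=\mu(A)\ge\frac\varepsilon2-\frac\varepsilon8-\frac\varepsilon8=\frac\varepsilon4$. Let $g$ be the extension of $f|_A$ given by Lemma 4.

The space $Y$ need not have type $p$, so we also need an $X$-valued extension of $f|_A$. Let $F=\pi\circ f$, where $\pi$ is the radial retraction of $X$ onto the ball of radius $R$. Since $\pi$ is 2-Lipschitz,
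$$
\|D_jF\|\le\min\{2\|D_jf\|,R\}\le2R^{1-\theta}\|D_jf\|^\theta .
$$
Hence $\mathbf E|\nabla F|_2\le2R^{1-\theta}$.

If $\|v\|\le R/2$ and $\|v'\|>R$, then $v-\pi v'$ is a convex combination of $v-v'$ and $v$, and $\|v\|\le\|v-v'\|$. So $\|v-\pi v'\|\le\|v-v'\|$. It follows that on $A$,
$$
|\nabla F|_p\le|\nabla f|_p\le(1+\varepsilon)^{1/\theta}.
$$

The functions $f$, $g$ and $F$ agree on $A$. Apply Proposition 3(a) to $g$, part (b) to $F$, and part (c) to $g-F$:
$$
\begin{aligned}
\mathbf E_A\|f-\mathbf E_Af\|&\le M_A(F)+M_A(g-F)+\tfrac{26}\alpha\Gamma(g)\\
&\le(1+\varepsilon)^{1/\theta}pT_p+\tfrac2\alpha\big(\Gamma(g)+2R^{1-\theta}\big)+\tfrac{26}\alpha\Gamma(g)\\
&\le(1+\varepsilon)^{1/\theta}pT_p+CK^{1/\theta-1/2}.
\end{aligned}
$$
Let $Z=\|f-\mathbf E_Af\|^\theta$. By Jensen's inequality and (13) with $q=1$,
$$
\mathbf EZ\le\mathbf E_AZ+\alpha^{-1}\mathbf E|Z-\mathbf EZ|\le(1+\varepsilon)(pT_p)^\theta+CK^{1-\theta/2}.
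$$
Taking the supremum over $f$ gives
$$
K\le(1+\varepsilon)(pT_p)^\theta+CK^{1-\theta/2}.
$$
By Young's inequality the last term is at most $\varepsilon K+C'$. Since $K$ is finite, we can absorb $\varepsilon K$ into the left side. Renaming $\varepsilon$ finishes the proof. ∎

For $p=1$, Proposition 5 gives (3), because every finite metric space embeds isometrically in $\ell_\infty$.

**Part 1.** Let $q=r/\theta\ge1$, and let $f$ be nonconstant. Choose $c$ so that $Z=\|f-c\|^\theta$ satisfies $\mathbf EZ\le(K+1)\mathbf Ew_f$. Pointwise,
$$
\Big\|\frac{f(x)-f(-x)}2\Big\|^\theta\le\max\{Z(x),Z(-x)\}\le\mathbf EZ+|Z(x)-\mathbf EZ|+|Z(-x)-\mathbf EZ| .
$$
Take $L_q$ norms, and use (13) together with $\|w_f\|_q=\||\nabla f|_p\|_r^\theta$. By Proposition 5,
$$
T_{p,r}^\theta\le(1+\varepsilon)(pT_p)^\theta+C_{p,\varepsilon}+1+2C_q .
$$
Raising to the power $1/\theta$ and renaming $\varepsilon$ proves part 1.

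**Part 2.** Let $n$ be odd, and let $f(x)=\operatorname{sign}(\sum x_j)\,v$ with $\|v\|=1$. The left side of (1) equals 1. The function $|\nabla f|_p$ is at most $n^{1/p}$. It vanishes outside the set $\{|\sum x_j|=1\}$, which has measure $O(n^{-1/2})$. Hence $\mathbf E|\nabla f|_p^r=O(n^{r/p-1/2})$, which tends to 0 when $r<p/2$.

**Part 3.** Suppose that $T_{p,r}\le cT_p+C$ for all Banach spaces. Given $f:\Omega\to X$, consider the map
$$
(x_{(i,m)})_{i\le N,\,m\le M}\longmapsto\big(f(x_{(i,m)})\big)_{i,m}
$$
from $\Omega^{NM}$ to $\ell_1^N(\ell_p^M(X))$. The type constant of this space is at most $N^{1-1/p}T_p(X)$. Apply (1), divide by $M^{1/p}$, and let $M\to\infty$. The law of large numbers and bounded convergence give
$$
N\Big\|\frac{f(x)-f(-x)}2\Big\|_p\le\big(cN^{1-1/p}T_p(X)+C\big)N^{1/p}\big\||\nabla f|_p\big\|_p .
$$
Letting $N\to\infty$ gives $T_{p,p}(X)\le cT_p(X)$ for every $X$. So $c\ge p$ by [FL]. ∎

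The last argument also shows that part 1, for any single value of $r$, implies the sharp bound $T_{p,p}\le pT_p$ for $p>1$.
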